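\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\numero}[1]{\refstepcounter{section}
\begin{center}{\bf \thesection .\ #1}\end{center}\nopagebreak}
\newcommand{\subnumero}[1]{\begin{center}{\em #1}\end{center}\nopagebreak}
\newcommand{\eop}{\hfill $/\!/\!/$\medskip}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\pp}{{\bf P}}
\newcommand{\af}{{\bf A}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\St}{\widetilde{S}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Twistor structures on monodromy orbit closures}

In this paper we prove a version of Deligne's semisimplicity theorem for
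nonabelian cohomology. Let $X\rightarrow S$ be a smooth projective morphism
with connected fibers, over a smooth connected quasiprojective variety with
base point $o$, and put $\Gamma =\pi _1(S,o)$. In degree one, Deligne's theorem
\cite{Hodge2} \cite{Finitude} implies that a $\Gamma$-invariant subspace of
$H^1(X_o,\rr )$ is a Hodge substructure on every fiber, apart from a summand on
which $\Gamma$ preserves a Euclidean metric. A subspace singled out by topology
is thus compatible with all the complex structures in the family.

The nonabelian $H^1$ is the character variety $M_B(X_o)$ of semisimple local
systems of rank $r$. The group $\Gamma$ acts on it by algebraic automorphisms.
Each fiber $X_s$ gives this space two further algebraic structures,
$M_{DR}(X_s)$ and $M_{Dol}(X_s)$, which are related to the first by
transcendental maps and fit with it into a twistor space \cite{SantaCruz}
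\cite{MTS}. The role of Hodge substructures is played by the {\em Hodge cycles}
defined in \S 1. These are subvarieties which are algebraic for all three
structures and stable under scaling of the Higgs field. At their general points
they are hyperk\"ahler submanifolds.

Let $Z\subset M_B(X_o)$ be an irreducible closed subvariety in which the
unitary points are Zariski dense. Outside a subset of smaller dimension, these
points form a manifold of real dimension $\dim _{\cc}Z$. We say that $Z$ has an
{\em isometric factor} if the stabilizer of $Z$ in $\Gamma$ preserves a
measurable field of positive semidefinite quadratic forms on the tangent spaces
of this manifold, not almost everywhere zero. This condition refers only to the
topological monodromy.

\medskip
\noindent
{\bf Main theorem} {\em Let $V$ be a unitary local system on $X_o$, and let $Z$
be an irreducible component of the Zariski closure of the orbit $\Gamma \cdot V$
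in $M_B(X_o)$. If $Z$ has no isometric factor, then $Z$ is a Hodge cycle on
every fiber of the family.

The same is true of any irreducible closed subvariety $Z$ which is invariant
under a subgroup of finite index in $\Gamma$ and has Zariski dense unitary
points.}
\medskip

The rank and the dimension of the fibers are arbitrary. The family need not
degenerate anywhere. As in the linear case, the hypothesis on isometric factors
cannot be dropped (\S 6). Without it we prove a splitting theorem: the unitary
locus is generically a local Riemannian product of a factor whose
complexification is hyperk\"ahler, and a factor whose metric is preserved by the
monodromy (Theorem \ref{product} and Proposition \ref{local}). For the universal
family of curves we get the following statement.

\medskip
\noindent
{\bf Corollary} {\em Let $Z$ be a component of the Zariski closure of the
mapping class group orbit of a unitary representation of a closed surface group
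of genus $g\geq 2$. Then either $Z$ is a Hodge cycle for every complex structure
on the surface, or every point of $Z$ lies on an algebraic curve in $Z$ along
which the characteristic polynomials of all simple closed loops are constant.}
\medskip

The expectation that invariant subvarieties should have a motivic, and hence
Hodge-theoretic, origin is discussed by Litt \cite{Litt} and Lam \cite{Lam}. We
take the term ``Hodge cycle'' from Lam, leaving out his integrality condition.
Most earlier work concerns the smallest and the largest orbit closures. Finite
orbits are the subject of the nonabelian fixed part theorems of
Katzarkov--Pantev \cite{KP} and Esnault--Kerz \cite{EK}, and of the work of
Landesman--Litt \cite{LL}. Zariski dense orbits were constructed by
Katzarkov--Pantev--Simpson \cite{KPS} and Banerjee \cite{Banerjee}. For $SU(2)$
and the full mapping class group there is the density theorem of Previte--Xia
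\cite{PX}. Our theorem applies to all the orbit closures in between. It falls
short of the full expectation in one important respect: we prove nothing about
invariant subvarieties in which the unitary points are not Zariski dense.

The proof works at the level of two-jets. By \cite[\S\S 7--8]{MTS} the jet spaces
of $M_B$ carry mixed twistor structures, and those of a Hodge cycle must be
substructures. We first control the tangent space, by showing that the volume of
the unitary locus is a plurisubharmonic function on $S$. The next obstruction is
a second fundamental form. Its norm turns out to be plurisubharmonic too, and
this forces it to vanish. No higher obstruction appears, because a totally
geodesic complex submanifold of the unitary locus determines a subspace of the
twistor space.

Several of these ideas have precedents. Hodge volumes of the real Zariski closure
of a unitary orbit are averaged in \cite{Nielsen}, for a moving puncture and
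with a different aim, and Proposition \ref{first} is of the same kind. The use of
an invariant measure to carry the fixed part theorem into dynamics, and the
appearance of an isometric part, follow the work of Filip \cite{Filip1}
\cite{Filip2} and Avila--Eskin--M\"oller \cite{AEM} on translation surfaces.
Proposition \ref{local} is a form of the naturality of the construction of Feix
\cite{Feix} and Kaledin \cite{Kaledin}. The main new step is Proposition
\ref{second}, together with the estimate of Lemma \ref{connection} which makes
it valid near reducible local systems and near the boundary of $S$.

The paper is arranged as follows.

{\em \S 1---Hodge cycles:} the facts we use about the twistor space, and the
reduction to a family of curves.

{\em \S 2---Variations of weight one:} two plurisubharmonic functions, and the
splitting of a subspace into a moving part and a constant part.

{\em \S 3---The unitary moduli space:} its K\"ahler metrics, and estimates for
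their volumes and Levi-Civita connections.

{\em \S 4---Averaging over an invariant subvariety:} the first and second order
arguments, and the splitting theorem.

{\em \S 5---Subspaces of the twistor space:} the passage from the unitary locus
to all of $Z$, and the proof of the main theorem.

{\em \S 6---The isometric factor:} two criteria, an example, and some questions.

{\em Notations:} all varieties are complex and reduced. We write $\St$ for the
universal cover of $S$ and fix a lift of $o$. A point $s\in \St$ identifies
$M_B(X_s)$ with $M_B(X_o)$, and ``on every fiber'' means for every $s\in \St$.
The letter $c$ denotes various constants, independent of $s$ and of the local
system.

\numero{Hodge cycles}

Let $W$ be a smooth connected projective variety. We use the following facts from
\cite[\S\S 4, 9, 11]{SantaCruz}.

\smallskip
(T1) The moduli space $M_{Hod}(W)\rightarrow \af ^1$ of $\lambda$-connections has
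fibers $M_{Dol}(W)$ over $0$ and $M_{DR}(W)$ over $1$, and carries an action of
$\Gm$. Over $\Gm$ it is analytically $M_B(W)\times \Gm$, with the action on the
second factor. Glueing it along this open set to $M_{Hod}(\overline{W})$ gives
Deligne's space $M_{Del}(W)\rightarrow \pp ^1$. This has an antiholomorphic
involution $\sigma$, given over $\Gm$ by
$(V,\lambda )\mapsto (\overline{V}^{\ast},-1/\overline{\lambda})$. Harmonic
metrics provide $\sigma$-invariant {\em preferred sections}. They define a
homeomorphism $M_B(W)\times \pp ^1\cong M_{Del}(W)$, compatible with pullback and
with direct sums. The preferred section of a unitary local system is constant in
$M_B(W)\times \Gm$.

\smallskip
(T2) Suppose $W$ is a curve of genus at least two. Over the irreducible locus,
$M_{Del}(W)$ is the twistor space of Hitchin's hyperk\"ahler manifold
\cite{Hitchin1}, and the preferred sections are the twistor lines. The
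homeomorphism of (T1) is a real analytic diffeomorphism there. At a unitary point
$V$, the normal bundle of the preferred section is the Rees bundle of the Hodge
structure $H^1(W,End\, V)$.

\smallskip
(T3) The complement in $M_{Hod}(W)$ of the nilpotent cone of $M_{Dol}(W)$ has a
geometric quotient by $\Gm$, which is a proper algebraic variety.

\smallskip
For a closed subvariety $Z\subset M_B(W)$, let $Z_{Hod}\subset M_{Hod}(W)$ be the
image of $Z\times \af ^1$ under the homeomorphism of (T1). We call $Z$ a
{\em Hodge cycle} on $W$ if $Z_{Hod}$ is a $\Gm$-stable closed algebraic
subvariety. Taking the fibers over $1$ and $0$, we see that $Z$ is then algebraic
in $M_{DR}(W)$, and algebraic and $\Gm$-stable in $M_{Dol}(W)$.

\subnumero{Reduction to a family of curves}

A component of an orbit closure has a stabilizer of finite index, and the points
of the orbit are dense in it. So it is enough to prove the second assertion of
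the main theorem. We may replace $S$ by a finite \'etale cover. This creates no
new isometric factor, since a field of semidefinite forms can be summed over
cosets.

Fix the fiber on which we want to show that $Z$ is a Hodge cycle. Over a Zariski
neighborhood $S'$ of the corresponding point of $S$, choose a smooth family
$C\subset X\times \pp ^2$ of complete intersection curves of genus $g\geq 2$. The
maps $\pi _1(S')\rightarrow \pi _1(S)$ and $\pi _1(C_s)\rightarrow \pi _1(X_s)$
are surjective. Hence $Z$ is an invariant closed subvariety of $M_B(C_s)$, with
the same monodromy action. If it is a Hodge cycle on $C_s$ then it is one on
$X_s$, because $Z_{Hod}$ for $X_s$ is the inverse image of $Z_{Hod}$ for $C_s$.
We may therefore assume that the family is $C\rightarrow S$.

Let $r_1,\ldots ,r_n$ be the ranks of the irreducible summands at a general point
of $Z$. The direct sum map
\[
M:=\prod _i M_B(C_o,r_i)\longrightarrow M_B(C_o,r)
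\]
is finite and equivariant. Choose a component $\hat{Z}$ of the inverse image of
$Z$ which maps onto $Z$. Its unitary points are Zariski dense. It meets the
smooth open set $M^{\circ}\subset M$ of tuples of irreducible local systems.
After another finite cover of $S$, it is $\Gamma$-invariant. We now write
$M_{Hod}$ and $M_{Del}$ for the fiber products corresponding to $M$, and note
that (T1) and (T2) apply to them.

Let $N\subset M^{\circ}$ be the set of unitary points. It is a manifold of real
dimension $\dim _{\cc}M^{\circ}$, so it is open in the fixed locus of the
antiholomorphic involution $V\mapsto \overline{V}^{\ast}$. This involution
preserves $\hat{Z}$. Consequently
\[
Y:=\hat{Z}^{\rm smooth}\cap N
\]
is a nonempty $\Gamma$-invariant semialgebraic manifold of real dimension
$k=\dim Z$, with $T_yY\otimes \cc =T_y\hat{Z}$. These notations remain in force
in \S\S 3--5.

\numero{Variations of weight one}

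Let $(T,\omega )$ be a real symplectic vector space. Let $I_s$, $s\in \St$, be a
family of complex structures on $T$ such that $g_s=\omega (\cdot ,I_s\cdot )$ is
symmetric and positive definite. Write $T_{\cc}=T'_s\oplus T''_s$ for the
eigenspaces of $i$ and $-i$, and assume that $T''_s$ varies holomorphically. This
is a polarized real variation of Hodge structure of weight one.

We calculate along a holomorphic disc in $\St$. Let $\partial$ and $\delbar$ be
the derivatives with respect to its coordinate. Decomposing them by type gives
\[
\partial =D'+\theta ,\qquad \delbar =D''+\theta ^{\ast}.
\]
Here $D'$ and $D''$ are the components of a metric connection preserving $T'$ and
$T''$. The operator $\theta$ kills $T'$ and maps $T''$ to $T'$, and
$\theta ^{\ast}$ is both its complex conjugate and its adjoint. We have
\begin{equation}
\label{flat}
\partial I=-2i\theta ,\qquad [D'',\theta ]=0,\qquad
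[D',D'']=-[\theta ,\theta ^{\ast}].
\end{equation}
These operators act as derivations on the tensor spaces of $T_{\cc}$, and the
last two identities continue to hold there. Norms are taken with respect to
$g_s$.

\begin{lemma}
\label{psh}
Let $v(s)$ be a smooth family of tensors. Suppose either that

{\rm (a)} $v$ is constant, or that

{\rm (b)} $D'v=0$ and $\theta ^{\ast}v=0$ along every disc.

\noindent
Then $\log |v|$ is plurisubharmonic where $v\neq 0$, and $\log (1+|v|^2)$ is
plurisubharmonic. If the latter function is pluriharmonic, then $v$ is constant
and $\theta v=\theta ^{\ast}v=0$.
\end{lemma}
{\em Proof:}
Put $n=|v|^2$. In case (a) we have $D'v=-\theta v$ and $D''v=-\theta ^{\ast}v$,
which gives
\[
\partial n=-2\langle \theta v,v\rangle =-2\langle v,\theta ^{\ast}v\rangle ,
\qquad
\partial \delbar n=2|\theta v|^2+2|\theta ^{\ast}v|^2.
\]
In case (b) we have $D'D''v=\theta ^{\ast}\theta v$ by (\ref{flat}), which gives
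\[
\delbar n=\langle D''v,v\rangle ,\qquad
\partial \delbar n=|D''v|^2+|\theta v|^2.
\]
In both cases $|\partial n|^2\leq n\,\partial \delbar n$. It follows that
$\partial \delbar \log n\geq 0$ and
\[
\partial \delbar \log (1+n)\geq \frac{\partial \delbar n}{(1+n)^2}\geq 0.
\]
If the left side vanishes then $\partial \delbar n=0$. In either case $v$ is then
killed by all four of $D'$, $D''$, $\theta$ and $\theta ^{\ast}$.
\eop

\subnumero{The moving part and the constant part}

The {\em constant part} $T_c\subset T$ is the space of vectors $v$ such that
$I_sv$ is independent of $s$. It is stable under each $I_s$, because $I_sv=w$
implies $I_sw=-v$. The metric $g_s$ on $T_c$ is independent of $s$. The
{\em moving part} $T_m$ is the $\omega$-orthogonal complement of $T_c$. Since
$\omega (I_sv,w)=-\omega (v,I_sw)$, it is the sum of the images of the operators
$I_s-I_{s'}$. The decomposition $T=T_m\oplus T_c$ is orthogonal for every $g_s$.

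\begin{lemma}
\label{split}
Let $E\subset T$ be a real subspace such that $E_{\cc}$ is stable under $\theta$
and $\theta ^{\ast}$, at every point of every disc. Then $E=E_m\oplus E_c$, where
$E_m=E\cap T_m$ and $E_c=E\cap T_c$. The space $E_m$ is the sum of the
$(I_s-I_{s'})E$, and it is stable under every $I_s$.
\end{lemma}
{\em Proof:}
Let $\Pi$ be the $g_s$-orthogonal projector onto $E$. It commutes with $\theta$
and $\theta ^{\ast}$, as these are adjoint to each other and preserve $E_{\cc}$.
The metric connection preserves $E_{\cc}$, so $\Pi$ is parallel for it. Hence
$\Pi$ is independent of $s$. By (\ref{flat}) it commutes with the derivatives of
$I_s$, and therefore with all the $I_s-I_{s'}$. So it preserves their common
kernel $T_c$ and the sum $T_m$ of their images. This proves everything except
the last assertion.

The commutator $Q=[\Pi ,I_s]$ is independent of $s$. Since
$I_s\theta =i\theta$, we have $Q\theta =i[\Pi ,\theta ]=0$, and in the same way
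$Q\theta ^{\ast}=0$. Thus $Q(I_s-I_{s'})=0$, so $Q$ vanishes on $T_m$. It follows
that $E_m=\Pi T_m$ is stable under $I_s$.
\eop

\numero{The unitary moduli space}

Let $\Sigma$ be the surface underlying $C_o$. For $y=(V_1,\ldots ,V_n)\in N$, let
$\uu _y=\bigoplus \uu (V_i)$ be the local system of skew-hermitian endomorphisms,
with its invariant inner product. Then $T_yN=H^1(\Sigma ,\uu _y)$, and cup
product gives a symplectic form $\omega$ on $N$.

For $s\in \St$, the Narasimhan--Seshadri theorem identifies $N$ with a product of
moduli spaces of stable bundles on $C_s$. The resulting complex structure $I_s$
is K\"ahler for $\omega$, and $g_s$ is the $L^2$ metric on harmonic forms
\cite{AB}. For fixed $y$ we are in the situation of \S 2, with
\[
T'=H^{0,1}(C_s,\uu _y\otimes \cc ),\qquad T''=H^{1,0}(C_s,\uu _y\otimes \cc ).
\]
The form $\omega$ identifies $T''$ with the holomorphic cotangent space of $N$.
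This is Serre duality. An element $\gamma \in \Gamma$ preserves $\omega$ and
carries $I_s$ to $I_{\gamma s}$.

Let $\nabla ^s$ be the Levi-Civita connection of $g_s$. Along a disc with
Kodaira--Spencer class $\mu$, the operator $\theta$ is cup product with $\mu$.
As a quadratic form on the cotangent bundle of $N$ it is, up to a constant,
$\alpha \mapsto \int \mu \,{\rm tr}(\alpha ^2)$. This is a holomorphic function,
as Hitchin observed in \cite{Hitchin2}. So $\theta$ is a holomorphic tensor on
$(N,I_s)$. After conjugation this says that
\begin{equation}
\label{hitchin}
\nabla ^s_{\xi}\theta ^{\ast}=0\qquad \mbox{for } \xi \in T'.
\end{equation}

We also need the derivative $\partial \nabla$ of the connection along the disc.
It is a one-form on $N$ with values in $End(T_{\cc})$.

\begin{lemma}
\label{type}
If $\xi \in T'$, then $(\partial \nabla )_{\xi}$ kills $T'$ and maps $T''$ to $T'$.
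\end{lemma}
{\em Proof:}
Put $h=\partial g=-2g(\cdot ,\theta \cdot )$. This symmetric form vanishes when
either argument is in $T'$. So do its covariant derivatives, since $\nabla$
preserves types. The variation of a Levi-Civita connection is given by
\[
2g((\partial \nabla )_{\xi}a,b)=
(\nabla _{\xi}h)(a,b)+(\nabla _ah)(\xi ,b)-(\nabla _bh)(\xi ,a).
\]
For $\xi \in T'$ only the first term remains, and it vanishes if $a$ or $b$ is in
$T'$.
\eop

\subnumero{Growth at infinity}

Put $K(s)=2\exp (2d(o,s))$, where $d$ is the Teichm\"uller distance between the
marked curves $C_o$ and $C_s$. We can represent $C_s$ by a smooth conformal
structure on $\Sigma$ of dilatation at most $K(s)$ with respect to $C_o$. The
squared $L^2$ norms of a one-form for the two structures then differ by a factor
of at most $K(s)$. Hence
\begin{equation}
\label{qc}
K(s)^{-1}g_o\leq g_s\leq K(s)g_o .
\end{equation}

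\begin{lemma}
\label{liouville}
A continuous $\Gamma$-invariant plurisubharmonic function $\Phi$ on $\St$ which
satisfies $\Phi \leq c\log K$ is constant.
\end{lemma}
{\em Proof:}
The function descends to $S$. It is enough to treat its pullback to a smooth
algebraic curve. Near a puncture with coordinate $q$, the family gives a
holomorphic map from the upper half plane to Teichm\"uller space. By Royden's
theorem \cite{Royden} this map does not increase distances, so
$\Phi \leq c\log \log (1/|q|)$ for small $q$. A subharmonic function with this
growth extends subharmonically across the puncture. The maximum principle on the
compactified curve finishes the proof.
\eop

\subnumero{Growth near the reducible locus}

Fix generators $\gamma _1,\ldots ,\gamma _{2g}$ of $\pi _1(\Sigma )$. For
$y\in N$ with monodromy $\rho$, let $\varepsilon (y)$ be the minimum of $1$ and
of the nonzero singular values of the map
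$x\mapsto (Ad\,\rho (\gamma _j)x-x)_j$ on the fiber of $\uu _y$. This is a
positive semialgebraic function on $N$.

\begin{lemma}
\label{integrable}
The volume of $(Y,g_o)$ is finite, and $\log \varepsilon$ is integrable on it.
\end{lemma}
{\em Proof:}
Choose a semialgebraic section over $Y$ of the map from the space of unitary
representations, which is a compact algebraic subset of a Euclidean space. Discard
a subset of dimension less than $k$. Partition the rest of the image according to
which coordinate projection to $\rr ^k$ has the largest Jacobian, and then into
sheets. This covers almost all of $Y$ by finitely many semialgebraic ${\cal C}^1$
charts, defined on bounded open subsets of $\rr ^k$, in which the matrices
$\rho (\gamma _j)$ have bounded derivatives.

A partition of unity turns a cocycle of bounded norm into a closed one-form of
bounded $L^2$ norm, uniformly over unitary $\rho$. So $g_o$ is bounded above in
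these charts, and the volume is finite.

In each chart $\varepsilon$ satisfies a polynomial equation
$\sum p_j(x)\varepsilon ^j=0$ with $p_0$ not identically zero. Hence
$|p_0|\leq c\,\varepsilon$. Since $\log |p_0|$ is locally integrable on $\rr ^k$,
the second assertion follows.
\eop

\begin{lemma}
\label{connection}
At any point $y\in N$, the tensor $\nabla ^s-\nabla ^o$ has $g_o$-norm at most
$c\,K(s)^3/\varepsilon (y)$.
\end{lemma}
{\em Proof:}
Let $y(t)$ be a path through $y$, let $a(t)$ be a vector field along it, and let
$b\in T_yN$. Assume that $\dot{y}(0)$, $a(0)$ and $b$ are unit vectors for $g_o$.
Represent $y(t)$ by flat unitary connections $d_t$ on a fixed bundle, $a(t)$ by
$d_t$-closed forms $\alpha _t$, and $b$ by a closed form $\eta$. With dots
denoting derivatives at $t=0$, put
\[
\xi =\dot{d},\qquad \Psi =\int _{\Sigma}\langle \dot{\alpha}\wedge \eta \rangle .
\]
The flat connections form a submanifold of an affine space with its $L^2$ metric
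for $C_s$. The projection to $N$ is a Riemannian submersion whose horizontal
vectors are the harmonic forms. Therefore, if $\xi$, $\eta$ and the $\alpha _t$
are harmonic on $C_s$, then $\Psi =\omega (\nabla ^s_{\dot{y}}a,b)$.

Start with representatives which are harmonic on $C_o$. We make them harmonic on
$C_s$ in three steps.

(1) Apply a gauge transformation $\exp (tu_1)$. This adds $du_1$ to $\xi$ and
$[\alpha _0,u_1]$ to $\dot{\alpha}$.

(2) Add $d_tu_2(t)$ to $\alpha _t$. This adds $d\dot{u}_2+[\xi ,u_2]$ to
$\dot{\alpha}$.

(3) Add $du_3$ to $\eta$.

\noindent
We have $d\eta =0$ and $d\dot{\alpha}=-[\xi \wedge \alpha _0]$. By Stokes' theorem
and the invariance of the inner product, each step changes $\Psi$ by a term
\begin{equation}
\label{triple}
\pm \int _{\Sigma}\langle u,[\eta _1\wedge \eta _2]\rangle .
\end{equation}
Here $du$ is the difference between the two harmonic representatives of one of
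our three vectors. The forms $\eta _1$ and $\eta _2$ represent the other two
vectors, and each is harmonic on $C_o$ or on $C_s$. So $du$, $\eta _1$ and
$\eta _2$ all have $L^2$ norm at most $2K(s)$ on $C_o$.

Flat sections of $\uu _y$ are central, so we may subtract one from $u$ without
changing (\ref{triple}). We claim that this can be done so that
$\| u\| \leq c\,\| du\| /\varepsilon (y)$. Lift $u$ to a fixed connected compact
domain of the universal cover, containing a fundamental domain and its translates
by the $\gamma _j$. By the Poincar\'e inequality, $u$ is within $c\| du\|$ of a
constant $x$ in $L^2$ on this domain. Equivariance gives
$|Ad\,\rho (\gamma _j)x-x|\leq c\| du\|$. Subtracting the invariant component of
$x$ proves the claim.

Finally, cover $\Sigma$ by fixed coordinate discs and use a partition of unity.
In a flat unitary frame on a disc, the components of $\eta _1$ and $\eta _2$ are
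exact. Wente's inequality \cite{Wente} states that
\[
\left| \int f\,dv\wedge dw\right| \leq
c\,\| df\| _{L^2}\| dv\| _{L^2}\| dw\| _{L^2}
\]
for functions on a disc with $f$ compactly supported. It bounds (\ref{triple}) by
$c(\| u\| +\| du\| )\| \eta _1\| \| \eta _2\| \leq c\,K(s)^3/\varepsilon (y)$.
\eop

\numero{Averaging over an invariant subvariety}

We will use the following remark twice. Suppose $f(s,y)$ is continuous and is
plurisubharmonic in $s$. Suppose it is dominated, locally in $s$, by a function
of $y$ which is integrable for a measure of full support. If its integral in $y$
is independent of $s$, then every $f(\cdot ,y)$ is pluriharmonic. Indeed, on any
disc the difference between the boundary mean and the central value is a
continuous nonnegative function of $y$ with integral zero.

\subnumero{First order}

\begin{proposition}
\label{first}
The volume measure $\nu$ of $(Y,g_s)$ is independent of $s$. It is finite and
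$\Gamma$-invariant. For every $y\in Y$, the space $T_yY\otimes \cc$ is stable
under $\theta$ and $\theta ^{\ast}$.
\end{proposition}
{\em Proof:}
Let $e(y)$ be a generator of $\bigwedge ^kT_yY$ of $g_o$-norm one. The volume of
$(Y,g_s)$ is
\[
F(s)=\int _Y|e(y)|_s\;d{\rm vol}_o(y).
\]
By Lemma \ref{integrable} and (\ref{qc}), this is finite and continuous, and
$F\leq cK^{k/2}$. It is $\Gamma$-invariant because $Y$ is. By Lemma \ref{psh}(a)
the integrand has plurisubharmonic logarithm, and this property passes to
integrals. Lemma \ref{liouville} now shows that $\log F$ is constant.

By the remark above, each function $s\mapsto |e(y)|_s$ is pluriharmonic. A
positive pluriharmonic function with plurisubharmonic logarithm is constant. So
$\nu$ is independent of $s$, and it is therefore invariant. Lemma \ref{psh} also
gives $\theta e(y)=\theta ^{\ast}e(y)=0$, which implies the last assertion.
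\eop

Lemma \ref{split} now gives a $\Gamma$-invariant splitting
\[
T_yY=E_m(y)\oplus E_c(y).
\]
The space $E_m(y)$ is spanned by the $(I_s-I_{s'})T_yY$, so its dimension is lower
semicontinuous in $y$. Let $Y'\subset Y$ be the set where this dimension is
locally constant. It is open, dense and invariant. Over $Y'$, both $E_m$ and
$E_c$ are smooth subbundles.

The next lemma replaces the theorem of the fixed part. It assumes integrability
only for differences. We will therefore need no information about the behavior of
$E_m$ near the boundary of $Y'$.

\begin{lemma}
\label{average}
Let $f\geq 0$ be a continuous function on $\St \times Y'$ which is
plurisubharmonic in $s$ and satisfies $f(\gamma s,\gamma y)=f(s,y)$. Suppose that
\[
|f(s,y)-f(o,y)|\leq c\,(\log K(s)+|\log \varepsilon (y)|).
\]
Then $f(\cdot ,y)$ is pluriharmonic for every $y\in Y'$.
\end{lemma}
{\em Proof:}
Put $\Phi (s)=\int _{Y'}(f(s,y)-f(o,y))\,d\nu (y)$. By Lemma \ref{integrable} this
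is a continuous plurisubharmonic function with $\Phi \leq c\log K$. We have
\[
\Phi (\gamma s)-\Phi (s)=\int _{Y'}\left( f(s,\gamma ^{-1}y)-f(s,y)\right) d\nu (y),
\]
and the integrand is integrable. If $f$ is replaced by $\min (f,j)$, the integral
is zero by invariance of $\nu$. This truncation does not increase the absolute
value of the integrand. Letting $j\rightarrow \infty$ and using dominated
convergence, we find that $\Phi$ is invariant. By Lemma \ref{liouville} it is
constant, and the remark at the start of the section applies.
\eop

\subnumero{Second order}

Let $P$ be the projector of $TN|_{Y'}$ onto $E_m$ along its $\omega$-orthogonal
complement. It is $\Gamma$-invariant and independent of $s$. It commutes with
every $I_s$, hence with $\theta$ and $\theta ^{\ast}$, and it is orthogonal for
every $g_s$.

\begin{proposition}
\label{second}
We have $\nabla ^s_{\xi}P=0$ for every $s\in \St$ and every $\xi \in E_m$.
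\end{proposition}
{\em Proof:}
Fix $y\in Y'$ and put $T=T_yN$. Define tensors in $Hom(T_{\cc},End\,T_{\cc})$ by
\[
B_s(\xi )=\nabla ^s_{P\xi}P,\qquad \beta _s(\xi )=B_s(\xi '),
\]
where $\xi '$ is the component of $\xi$ in $T'_s$. The tensor $B_s$ is real, so
$B_s=\beta _s+\overline{\beta}_s$ and $|B_s|^2=2|\beta _s|^2$. Since $I_s$ is
parallel and commutes with $P$, each $B_s(\xi )$ preserves $T'_s$ and $T''_s$. We
show that $\beta$ satisfies condition (b) of Lemma \ref{psh}.

First,
\[
(\theta ^{\ast}\beta )(\xi )=
[\theta ^{\ast},\beta (\xi )]-\beta (\theta ^{\ast}\xi ).
\]
The second term is zero because $\theta ^{\ast}\xi \in T''$. To treat the first,
differentiate the identity $[\theta ^{\ast},P]=0$ in the direction $P\xi '$. This
direction is tangent to $Y'$ and lies in $T'$. By (\ref{hitchin}) we get
$[\theta ^{\ast},\beta (\xi )]=0$. Thus $\theta ^{\ast}\beta =0$.

Next, $D'\beta$ vanishes on $T''$, because $\beta$ does and $D'$ preserves types.
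The space $T'$ varies antiholomorphically, so it is spanned by local sections
$\xi (s)$ with $D'\xi =\partial \xi =0$. For such a section,
\[
\partial (\beta (\xi ))=[(\partial \nabla )_{P\xi},P].
\]
By Lemma \ref{type} the right side kills $T'$ and maps $T''$ to $T'$. Since
$\beta (\xi )$ preserves types, $D'(\beta (\xi ))$ is the type-preserving component
of the left side. It is therefore zero. Thus $D'\beta =0$.

It follows that $f(s,y)=\log (1+|\beta _s|^2)$ is plurisubharmonic in $s$. It is
invariant under $\Gamma$. We have
\[
B_s(\xi )-B_o(\xi )=[(\nabla ^s-\nabla ^o)_{P\xi},P],
\]
so Lemma \ref{connection} and (\ref{qc}) give the bound required in Lemma
\ref{average}. Hence $f(\cdot ,y)$ is pluriharmonic. By Lemma \ref{psh},
$\beta _s$ is independent of $s$.

This constant tensor vanishes on $T''_s$ for every $s$. The $T''_s$ are
Lagrangian, so their sum is the $\omega$-orthogonal complement of their
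intersection. The intersection lies in $T_c\otimes \cc$, so the sum contains
$T_m\otimes \cc$. Thus $\beta _s$ vanishes on $E_m$, and so does $B_s$.
\eop

\begin{theorem}
\label{product}
For every $s\in \St$, the splitting $TY'=E_m\oplus E_c$ makes $(Y',g_s)$ locally a
Riemannian product. The leaves of $E_m$ are totally geodesic complex submanifolds
of $(N,I_s,g_s)$. The metric on $E_c$ is independent of $s$ and is preserved by
$\Gamma$.
\end{theorem}
{\em Proof:}
By Proposition \ref{second}, if $a$ and $b$ are sections of $E_m$ then so is
$\nabla ^s_ab$. Hence $E_m$ is integrable and its leaves are totally geodesic in
$N$. They are complex by Lemma \ref{split}.

Let $q$ be the form on $TY$ which equals $g_s$ on $E_c$ and has kernel $E_m$. It
is independent of $s$, and therefore $\Gamma$-invariant.

It remains to show that $E_c$ is totally geodesic in $Y'$. For sections $a,b$ of
$E_c$ and $e$ of $E_m$, Koszul's formula gives
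\[
2g_s(\nabla ^s_ab,e)=g_s(P[a,b],e)-({\cal L}_eq)(a,b).
\]
The expressions $P[a,b]$ and $({\cal L}_eq)(a,b)$ define $\Gamma$-invariant tensors
which do not depend on $s$. Extend them to tensors on $TN|_{Y'}$ using the
orthogonal projections onto $E_m$ and $E_c$, which do not depend on $s$ either.
Let $\tau$ be one of the two. By Lemma \ref{psh}(a) and (\ref{qc}), Lemma
\ref{average} applies to $\log (1+|\tau |^2)$. So $\tau$ is killed by all $\theta$
and $\theta ^{\ast}$. These act only on its $E_m$ factor, and no nonzero vector or
covector of the moving part is killed by all of them. Hence $\tau =0$.
\eop

\numero{Subspaces of the twistor space}

In this section we fix $s\in \St$ and form $M_{Hod}$ and $M_{Del}$ for the curve
$C_s$. A real analytic submanifold $L\subset N$ has a complexification $L_{\cc}$,
which is a germ of complex submanifold of $M^{\circ}$ along $L$.

\begin{proposition}
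\label{local}
Let $L\subset N$ be a totally geodesic complex submanifold, let $y\in L$, and let
$\zeta$ be the preferred section through $y$. The preferred sections through the
points of $L_{\cc}$ near $y$ sweep out a germ of complex submanifold of $M_{Del}$
along $\zeta$. The vector field of the $\Gm$-action is tangent to it. In
particular $L_{\cc}$ is a hyperk\"ahler submanifold of $M^{\circ}$ near $y$.
\end{proposition}
{\em Proof:}
Let $\ell$ be the complex dimension of $L$. The open subset of $M_{Hod}$ where the
underlying bundles are stable is a holomorphic torsor over $N\times \af ^1$ under
the cotangent bundle $T''N$. Let $j:N\rightarrow M_{DR}$ be the section given by
the unitary connections. We have $T_{j(y)}M_{DR}=T'_yN\oplus T''_yN$, the second
summand is the vertical space, and the derivative of $j$ is
$\xi \mapsto \xi '+\xi ''$.

Since $L$ is totally geodesic, the subbundle $\Ee =T''L$ of the cotangent bundle
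$T''N|_L$ is parallel. It is therefore holomorphic, and we may form the quotient
torsor $(M_{DR}|_L)/\Ee$. The section of this quotient induced by $j$ has
derivative $\xi \mapsto \xi '$, so it is holomorphic. Consequently
\[
L^{+}=\{ \lambda j(x)+e\; :\; x\in L,\ \lambda \in \af ^1,\ e\in \Ee _x\}
\]
is a $\Gm$-stable complex submanifold of $M_{Hod}$, smooth over $\af ^1$. Its fiber
over $1$ has dimension $2\ell$ and contains the totally real submanifold $j(L)$ of
real dimension $2\ell$. So this fiber equals $L_{\cc}$ near $y$. By equivariance,
$L^{+}$ agrees with $L_{\cc}\times \Gm$ along $\zeta (\Gm )$.

Replacing $C_s$ by its conjugate changes $I_s$ to $-I_s$ and preserves the metric.
The same construction therefore gives a submanifold $L^{-}$ in the other chart of
$M_{Del}$, which also agrees with $L_{\cc}\times \Gm$ along $\zeta (\Gm )$. The
two glue to a germ of complex submanifold ${\cal Q}$ along $\zeta$, tangent to the
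$\Gm$-action. The involution $\sigma$ preserves $L_{\cc}\times \Gm$, so it
preserves ${\cal Q}$.

The normal bundle of $\zeta$ in ${\cal Q}$ is a subbundle of its normal bundle in
$M_{Del}$, and over $\Gm$ it equals $T_yL\otimes \cc$. By (T2) it is the Rees bundle
of the Hodge substructure $T_yL$, so it is isomorphic to ${\cal O}(1)^{2\ell}$. By
Kodaira's theorem, the sections of ${\cal Q}$ near $\zeta$ form a complex manifold
whose tangent space is the space of sections of this bundle. The
$\sigma$-invariant ones form a real manifold of dimension $4\ell$.

For a twistor structure of weight one with an antipodal real structure,
evaluation of the real sections at any point of $\pp ^1$ is an isomorphism onto
the fiber \cite[\S 2]{MTS}. So the invariant sections of ${\cal Q}$ sweep out a
neighborhood of $\zeta$ in ${\cal Q}$, and their values at $1$ fill a neighborhood
of $y$ in $L_{\cc}$. The same argument in $M_{Del}$ shows that an invariant section
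near $\zeta$ is determined by its value at $1$. It is therefore a preferred
section.
\eop

\subnumero{Algebraicity}

\begin{proposition}
\label{global}
Suppose some nonempty open subset of $Y$ is a totally geodesic complex submanifold
of $(N,I_s,g_s)$. Then $Z$ is a Hodge cycle on $C_s$.
\end{proposition}
{\em Proof:}
Let $U=\hat{Z}^{\rm smooth}\cap M^{\circ}$. It is connected and dense in
$\hat{Z}$. By (T2), the image $U_{Hod}$ of $U\times \af ^1$ is a connected real
analytic submanifold of the smooth locus of $M_{Hod}$. The complexification of an
open subset of $Y$ is a germ of $U$. So Proposition \ref{local} shows that, on a
nonempty open set, the tangent spaces of $U_{Hod}$ are complex and contain the
vector field of the $\Gm$-action. These are real analytic conditions, so they hold
everywhere. Thus $U_{Hod}$ is a complex manifold of dimension $k+1$.

By (T1) its closure is $\hat{Z}_{Hod}$. The closed set
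$F=\hat{Z}_{Hod}-U_{Hod}$ is the image of $(\hat{Z}-U)\times \af ^1$. Decompose the
points of $\hat{Z}-U$ into irreducible summands. This covers $\hat{Z}-U$ by the
images, under direct sum maps, of finitely many smooth varieties of dimension less
than $k$, each contained in a product of moduli spaces of irreducible local
systems. By (T1) and (T2), $F$ is then covered by finitely many smooth images of
manifolds of real dimension at most $2k$. Its $(2k+1)$-dimensional Hausdorff
measure is therefore zero, in any local embedding of $M_{Hod}$.

Shiffman's theorem \cite{Shiffman} says that a $p$-dimensional analytic subset of
the complement of a closed set of zero $(2p-1)$-dimensional measure has analytic
closure. So $\hat{Z}_{Hod}$ is analytic. The $\Gm$-orbit of a point of $U_{Hod}$
stays in it for parameters near $1$, hence for all parameters. By density,
$\hat{Z}_{Hod}$ is $\Gm$-stable.

The direct sum map $M_{Hod}\rightarrow M_{Hod}(C_s,r)$ is holomorphic and
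equivariant, and it is proper by (T1). Hence $Z_{Hod}$ is a $\Gm$-stable closed
analytic subset. Away from the nilpotent cone it is the inverse image of an
analytic subset of the proper variety of (T3). That subset is algebraic by GAGA.
Finally, $Z_{Hod}$ is the closure of its part over $\Gm$, which does not meet the
nilpotent cone. So $Z_{Hod}$ is algebraic.
\eop

\begin{theorem}
\label{criterion}
If $E_c(y)=0$ at one point $y\in Y$, then $Z$ is a Hodge cycle on $C_s$ for every
$s\in \St$.
\end{theorem}
{\em Proof:}
By semicontinuity $E_m=TY$ in a neighborhood of $y$. This neighborhood lies in
$Y'$. By Theorem \ref{product} it is a totally geodesic complex submanifold for
every $s$, and Proposition \ref{global} applies.
\eop

\noindent
{\em Proof of the main theorem:}
Make the reductions of \S 1, and suppose that $Z$ is not a Hodge cycle on the
chosen fiber. By Theorem \ref{criterion}, $E_c(y)\neq 0$ for every $y\in Y$. The
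form $q$ in the proof of Theorem \ref{product} is then an invariant measurable
field of positive semidefinite forms on $Y$ which is nowhere zero. Outside subsets
of smaller dimension, the map from $Y$ to the unitary locus of $Z$ is a surjective
local diffeomorphism with finite fibers. Summing $q$ over the fibers gives an
isometric factor of $Z$.
\eop

\numero{The isometric factor}

In the next two statements, $C\rightarrow S$ is a family of curves of genus at
least two. The first involves only the linear Hodge theory of a single local
system.

\begin{corollary}
Let $V$ be an irreducible unitary local system on $C_o$. Suppose that the variation
$H^1(C_s,\uu (V))$ on $\St$ has no constant part. Then every component of the
Zariski closure of $\Gamma \cdot V$ is a Hodge cycle on every fiber.
\end{corollary}
{\em Proof:}
The singular locus of the orbit closure is closed, invariant and nowhere dense, so
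it does not contain $V$. Thus $V$ lies on a single component $Z$ and belongs to the
corresponding manifold $Y$. The hypothesis gives $E_c(V)=0$, so Theorem
\ref{criterion} applies. The other components are translates of $Z$.
\eop

Call a simple closed loop $\delta \subset \Sigma$ {\em vanishing} if the curves
$C_s$, $s\in \St$, contain annuli of arbitrarily large modulus with core homotopic
to $\delta$. The vanishing cycles of a Lefschetz pencil are examples.

\begin{corollary}
\label{loops}
Let $Z\subset M_B(C_o)$ be an irreducible closed subvariety with Zariski dense
unitary points, invariant under a subgroup of finite index in $\Gamma$. Either $Z$
is a Hodge cycle on every fiber, or every point of $Z$ lies on an algebraic curve
in $Z$ along which the characteristic polynomials of all vanishing loops are
constant.
\end{corollary}
{\em Proof:}
Suppose the first alternative fails. Then $E_c(y)\neq 0$ for all $y\in Y$. Take
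$v\in E_c(y)$, a vanishing loop $\delta$, and a flat unit section $x$ of $\uu _y$
along $\delta$. If $C_s$ contains an annulus of modulus $m$ around $\delta$, then
the Cauchy--Schwarz inequality on the circles of this annulus gives
\[
|v|_s^2\geq m\left( \int _{\delta}\langle x,v\rangle \right) ^2.
\]
The left side is independent of $s$ and $m$ is unbounded, so the integral is zero.
By duality, $v$ restricts to zero in $H^1(\delta ,\uu _y)$. Hence the
characteristic polynomial of $\delta$ has derivative zero along $v$.

The pairs of points of $Z$ with the same characteristic polynomials on all
vanishing loops form a closed subset of $Z\times Z$. By noetherianity, finitely
many loops suffice to define it. Let $p$ be the morphism on $Z$ given by their
characteristic polynomials. The differential of its pullback to $\hat{Z}$ has a
kernel at every point of the Zariski dense set $Y$. So $p$ is not generically
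finite, and every component of every fiber has positive dimension.
\eop

Take for $S$ a moduli space of curves with level structure. Then $\St$ is
Teichm\"uller space, $\Gamma$ has finite index in the mapping class group, and every
essential simple closed loop is vanishing. This gives the corollary stated in the
introduction.

\subnumero{An example}

Faltings \cite{Faltings} constructed an abelian scheme $A\rightarrow S$ with no
isotrivial factor, whose local system $H^1(A_s,{\bf Z})$ has an endomorphism which
does not respect the Hodge structure. The graph of this endomorphism defines an
invariant subtorus $Z$ in the torus of rank one local systems on $A_o\times A_o$.
Its tangent space is not a Hodge substructure, so $Z$ is not a Hodge cycle.

No nontrivial character of $Z$ has a finite $\Gamma$-orbit, because there is no
isotrivial factor. By Fourier series, $\Gamma$ acts ergodically on the maximal
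compact subgroup of $Z$. Hence $Z$ is the Zariski closure of a unitary orbit. The
hypothesis of the main theorem is therefore needed already in rank one.

\medskip
{\em Questions:} In this example the isometric factor is flat. Is that true for
every unitary orbit closure? We have proved de Rham algebraicity one fiber at a
time. When $S$ is not compact, do the resulting subvarieties form an algebraic
subvariety of $M_{DR}(X/S)$? Finally, what can replace the finite measure $\nu$ for
an orbit which is not relatively compact?

\end{document}
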